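\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\n}[1]{\mathcal{#1}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\wm}{\widetilde{\mathfrak{m}}}
\newcommand{\wG}{\widetilde{G}}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\wK}{\widetilde{K}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Frob}{Frob}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

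\begin{document}

\title[Classicality for $\GL_2$ over CM fields]{Local-global compatibility and classicality for the completed cohomology of $\GL_2$ over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a CM field that properly contains an imaginary quadratic field, and let $p\geq 5$ split completely in $F$. We study the completed cohomology of $\GL_2/F$ at a non-Eisenstein, decomposed generic maximal ideal. We prove that every characteristic zero point of the Hecke algebra has a non-zero eigenspace of finite length, and that its constituents, in every degree, are those predicted by the $p$-adic local Langlands correspondence. We deduce that a point whose Galois representation is absolutely irreducible and de Rham with distinct weights at every place above $p$ comes from a cuspidal automorphic representation. There is no hypothesis on slopes and no Taylor--Wiles hypothesis, and the residual eigensystem may come from a torsion class.
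\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p\geq 5$ and a sufficiently large finite extension $E$ of $\Qp$ with ring of integers $\n{O}$. Let $F$ be an imaginary CM field with complex conjugation $c$ and maximal totally real subfield $F^+$, and put $r=[F^+:\bb{Q}]$. We assume throughout that
\begin{equation}\label{eqHyp}
F\text{ contains an imaginary quadratic field,}\quad r\geq 2,\quad p\text{ splits completely in }F.
\end{equation}
Let $K^p\subset\GL_2(\bb{A}_F^{\infty,p})$ be the principal congruence subgroup of some level $n\geq 3$ prime to $p$, and let $S$ be the set of primes dividing $np\,\mathrm{disc}(F)$. For a compact open subgroup $K_p$ of $\prod_{v\mid p}\GL_2(F_v)$, let $X_{K_p}$ be the locally symmetric space of $\GL_2/F$ of level $K^pK_p$. It is a real manifold of dimension $4r-1$. Its completed cohomology \cite{Eme06a} is
\[
H^q=\varinjlim_{K_p}H^q(X_{K_p},E/\n{O}),\qquad \widehat{H}^q=\Hom_{\n{O}}(E/\n{O},H^q)[1/p].
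\]

For the modular curve, the link between the action of $\GL_2(\Qp)$ on completed cohomology and the $p$-adic Hodge theory of Galois representations is well understood. Emerton \cite{Eme11} showed that the Hecke eigenspaces realize the $p$-adic local Langlands correspondence, and deduced that de Rham eigensystems with distinct weights are classical. The geometric side of this link is $p$-adic Eichler--Shimura theory. Rodr\'iguez Camargo \cite{RC23} uses the Hodge--Tate period map to interpolate Faltings's decomposition and to describe overconvergent cohomology of small slope, and Pan \cite{Pan22b} studies the locally analytic vectors without restriction on the slope.

The spaces $X_{K_p}$ have no complex structure. They carry no period map and their cohomology has no Galois action. Moreover, classical eigensystems are not expected to be Zariski dense, so one cannot argue by interpolation from them. The purpose of this paper is to prove local-global compatibility and classicality for these spaces.

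Let $\bb{T}^S$ be the spherical Hecke algebra over $\n{O}$ outside $S$, and let $\m$ be a maximal ideal in the support of $\bigoplus_qH^q$. Scholze \cite{Sch15} attaches to it a semisimple representation $\overline{\rho}_\m$ of $G_F$. We say that $\m$ is \emph{non-Eisenstein} if $\overline{\rho}_\m$ is absolutely irreducible. A residual representation of $G_F$ is \emph{decomposed generic} if there is a prime $\ell\neq p$, split completely in $F$, such that at every $w\mid\ell$ it is unramified and no two eigenvalues of $\Frob_w$ have ratio $\ell$.

Let $\bb{T}$ be the closure of the image of $\bb{T}^S$ in $\End_{\n{O}}(\bigoplus_qH^q_\m)$, for the topology of pointwise convergence. A continuous homomorphism $x:\bb{T}\to\n{O}$ has an associated representation $\rho_x:G_F\to\GL_2(E)$. It is obtained as a limit of the representations of \cite{Sch15} and \cite[Theorem 2.3.7]{ACC}, since the nilpotent ideals there have bounded exponent. We write $\rho_{x,v}$ for its restriction to $G_{F_v}=G_{\Qp}$.

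Every absolutely irreducible admissible unitary Banach representation of $\GL_2(\Qp)$ has a \emph{parameter}, which is a semisimple two-dimensional representation of $G_{\Qp}$ (Definition \ref{DefParameter}). An absolutely irreducible $\rho$ is the parameter of exactly one representation $\Pi(\rho)$. Our first result is the following.

\begin{theo}[Theorem \ref{TheoLGC}]\label{TheoIntroLGC}
Suppose that $\m$ is non-Eisenstein and that $\overline{\rho}_\m$ is decomposed generic. Let $x:\bb{T}\to\n{O}$ be a continuous homomorphism.
\begin{enumerate}
\item The eigenspace $\bigoplus_q\widehat{H}^q[x]$ is non-zero and has finite length as a Banach representation of $\prod_{v\mid p}\GL_2(\Qp)$.
\item After a finite extension of $E$, each of its Jordan--H\"older factors is of the form $\widehat{\bigotimes}_{v\mid p}\Pi_v$, where $\Pi_v$ has parameter $\rho_{x,v}^{ss}$.
\end{enumerate}
In particular, if all the $\rho_{x,v}$ are absolutely irreducible, then every Jordan--H\"older factor is isomorphic to $\widehat{\bigotimes}_{v\mid p}\Pi(\rho_{x,v})$.
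\end{theo}

The second result is the classicality theorem.

\begin{theo}[Theorem \ref{TheoClassicality}]\label{TheoIntroClass}
Keep the hypotheses of Theorem \ref{TheoIntroLGC}. Suppose that for every $v\mid p$ the representation $\rho_{x,v}$ is absolutely irreducible and de Rham with distinct Hodge--Tate weights. Then $x$ is the eigensystem of a regular algebraic cuspidal automorphic representation of $\GL_2(\bb{A}_F)$.
\end{theo}

\begin{remark}\label{RemarkIntro}
\begin{enumerate}
\item The weights and inertial types in Theorem \ref{TheoIntroClass} are arbitrary. We do not assume that the weights at different places satisfy the symmetry imposed by purity; this is part of the conclusion. Nor do we assume that $\m$ is already known to come from an automorphic representation.
\item There are two limitations. The proof does not cover imaginary quadratic fields (see Remark \ref{RemarkBianchi}). When $\rho_{x,v}$ is reducible, it sees only the semisimplification, and this is why Theorem \ref{TheoIntroClass} assumes local irreducibility.
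\end{enumerate}
\end{remark}

We now describe the proof. By Pa\v{s}k\=unas's description of the Bernstein centre, each $\gamma\in G_{\Qp}$ defines an endomorphism $t_v(\gamma)$ of $H^q$, built only from the action of $\GL_2(F_v)$. We must compare it with the trace of $\gamma$ in the Galois representation, which is built only from Hecke operators away from $p$.

The comparison takes place on the Shimura variety $\wX$ of the quasi-split group $U(2,2)$ over $F^+$, of complex dimension $d=4r$. As level at $p$ we take the group $\mathbf{N}_0$ of integral points of the unipotent radical of the Siegel parabolic. By the vanishing theorem of Caraiani and Scholze, which rests on the Hodge--Tate period map of $\wX$, the module
\[
A=H^d_c(\wX_{\mathbf{N}_0},E/\n{O})_{\wm}
\]
is the top compactly supported cohomology group. We deduce that it is spanned by cusp forms that are principal series of a very regular kind at a chosen place above $p$. The Bernstein centre of the Levi subgroup acts on the ordinary part of $A$, and on these cusp forms the comparison is a local computation.

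The same vanishing theorem shows that $A$ contains the cohomology of the boundary in degree $d-1$. Using the cohomology of $\mathbf{N}_0$ and two Bruhat cells, we find every $H^q_\m$ as a subquotient in this one degree. This gives an exact identity of endomorphisms of $H^q_\m$ (Theorem \ref{TheoIdentity}):
\begin{equation}\label{eqIntroIdentity}
\widetilde{t}(\gamma)=t_v(\gamma)+\varepsilon(\gamma)^{-3}\,t_{v^c}(\gamma^{-1})\qquad(\gamma\in G_{F_v}).
\end{equation}
Here $\widetilde{t}$ is a four-dimensional pseudocharacter with values in $\bb{T}$, and $\varepsilon$ is the cyclotomic character. Both theorems follow from \eqref{eqIntroIdentity}.

Section \ref{SectionLocal} contains the local representation theory. Section \ref{SectionUnitary} studies the module $A$ and proves \eqref{eqIntroIdentity}. In Section \ref{SectionMain} we prove the two theorems and compare them with earlier work.

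\subsection*{Notation}
We enlarge $E$ whenever necessary. The Artin map sends uniformizers to geometric Frobenius elements, and we use it to identify characters of $G_{\Qp}$ with unitary characters of $\Qp^\times$. Thus $\varepsilon(a)=a|a|$, and $\varepsilon$ has Hodge--Tate weight $-1$. For a representation $\pi$ of $\GL_m(\Qp)$ we put $\rec^T(\pi)=\rec(\pi\otimes|\det|^{(1-m)/2})$. We write $V_\lambda$ for the algebraic representation of highest weight $\lambda$. These are the conventions of \cite{ACC}. Parabolic induction is not normalized.

A \emph{torsion representation} of a $p$-adic group is a smooth representation on a torsion $\n{O}$-module. It is \emph{admissible} if the $p$-torsion of its invariants under each compact open subgroup is finite, and \emph{locally admissible} if it is a union of admissible subrepresentations. The $H^q$ are admissible \cite{Eme06a}. For a torsion representation $H$ we write $H^\vee$ for its Pontryagin dual and $\widehat{H}=\Hom_{\n{O}}(E/\n{O},H)[1/p]$. All Banach representations are unitary.

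\section{The Bernstein centre and ordinary parts}\label{SectionLocal}

In this section we define the operators $t(\gamma)$ and record a finiteness property of the Bernstein centre. We then compute ordinary parts for the two kinds of representations of $\GL_4(\Qp)$ that will occur globally.

\subsection{The universal trace}

Let $G=\GL_2(\Qp)$, with upper triangular Borel subgroup $B$. For an absolutely irreducible $\rho:G_{\Qp}\to\GL_2(E)$, let $\Pi(\rho)$ be the absolutely irreducible admissible Banach representation that Colmez's functor sends to $\rho\otimes\varepsilon$. Its central character is $\varepsilon\det\rho$. It has non-zero locally algebraic vectors if and only if $\rho$ is de Rham with distinct Hodge--Tate weights \cite{Col10}, \cite[Theorem 1.3]{CDP14}.

\begin{definition}\label{DefParameter}
An absolutely irreducible admissible Banach representation of $G$ has \emph{parameter} $\rho$ if it is isomorphic to $\Pi(\rho)$. It has parameter $\delta_1\varepsilon^{-1}\oplus\delta_2$ if it is a subquotient of the continuous induction $\Ind_B^G(\delta_1\otimes\delta_2)$ of unitary characters.
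\end{definition}

We use the following results of Pa\v{s}k\=unas, restated in our normalization.

\begin{theo}[{\cite{Pas13}, see also \cite{PT21}}]\label{TheoPaskunas}
Let $\zeta:\Qp^\times\to\n{O}^\times$ be continuous. The category of locally admissible torsion representations of $G$ with central character $\zeta$ is locally finite and is a product of blocks. Consider a block whose simple objects are absolutely irreducible, and let $Q$ be the dual of the injective envelope of their direct sum.
\begin{enumerate}
\item The functor $H\mapsto\Hom(Q,H^\vee)$ is an anti-equivalence from the block to the category of compact modules over $\n{E}=\End(Q)$.
\item The ring $\n{E}$ is finite over its centre. The centre is the universal deformation ring $R^\zeta$ of a two-dimensional residual pseudocharacter of $G_{\Qp}$, with fixed determinant $\zeta\varepsilon^{-1}$.
\item The absolutely simple finite-dimensional $\n{E}[1/p]$-modules correspond to the absolutely irreducible admissible Banach representations in the block. After a finite extension of $E$ each of these has a parameter, and the universal trace $t^\zeta:G_{\Qp}\to R^\zeta$ acts on it by the trace of the parameter.
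\end{enumerate}
The identification in (2) is compatible with twists and with extension of scalars.
\end{theo}

We need to let the central character vary. Let $\Psi$ be the antidiagonal permutation matrix, and put $\theta(g)=\Psi\,{}^tg^{-1}\Psi$.

\begin{lem}\label{LemTrace}
Every locally admissible torsion representation $H$ of $G$ carries endomorphisms $t_H(\gamma)$, for $\gamma\in G_{\Qp}$. They are natural in $H$, compatible with extension of scalars, and locally constant in $\gamma$ on each vector. Moreover:
\begin{enumerate}
\item If $\Pi$ has parameter $\rho$ and $\Pi^\circ$ is an open bounded $G$-stable lattice, then $t(\gamma)=\tr\rho(\gamma)$ on $\Pi/\Pi^\circ$.
\item For a unitary character $\chi$ one has $t_{H\otimes\chi\circ\det}(\gamma)=\chi(\gamma)t_H(\gamma)$.
\item One has $t_{H\circ\theta}(\gamma)=\varepsilon(\gamma)^{-1}t_H(\gamma^{-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
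It suffices to construct $t$ naturally on finitely generated representations, and by Galois descent we may enlarge $\n{O}$. On such a representation the centre acts through a finite quotient. After decomposing $H$, we may assume that it acts by $\omega=\zeta\psi$. Here $\zeta$ is a character of finite order prime to $p$, and $\psi$ is an action of the pro-$p$ completion $\Gamma\cong\Zp^2$ of $\Qp^\times$.

Since $p$ is odd, $\psi$ has a canonical square root. Let $H'$ be $H$ with $g$ acting by $g\,\psi(\det g)^{-1/2}$. It is admissible with central character $\zeta$, and we define
\[
t_H(\gamma)=\psi(\gamma)^{1/2}\,t^\zeta_{H'}(\gamma).
\]
This is a two-dimensional pseudocharacter of determinant $\omega\varepsilon^{-1}$. Properties (1) and (2) follow from Theorem \ref{TheoPaskunas}. Up to an inner automorphism, $\theta(g)$ equals $g\det(g)^{-1}$. Hence $t_{H\circ\theta}(\gamma)=\omega(\gamma)^{-1}t_H(\gamma)$. This gives (3), since $t_H(\gamma^{-1})=\varepsilon(\gamma)\omega(\gamma)^{-1}t_H(\gamma)$.
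\end{proof}

Let $\rho:G_{\Qp}\to\GL_2(E)$ be de Rham with weights $h<h'$, and suppose that $\WD(\rho)$ is a sum of two characters that differ on inertia. Let $\pi$ be the irreducible principal series with $\rec^T(\pi)=\WD(\rho)$, and put
\[
\BS(\rho)=\pi\otimes V_{(h'-1,h)}^\vee .
\]

\begin{lem}\label{LemBS}
Let $H$ be a locally admissible torsion representation of $G$, and let $f:\BS(\rho)\to H$ be $\n{O}[G]$-linear. Then $t(\gamma)=\tr\rho(\gamma)$ on the image of $f$.
\end{lem}

\begin{proof}
Since $H$ is torsion, $\ker f$ contains a non-zero vector. The $\n{O}[G]$-module $L$ that it generates spans the irreducible representation $\BS(\rho)$ over $E$. Therefore $\BS(\rho)/L=\Pi/\Pi^\circ$, where $\Pi$ is the universal unitary completion of $\BS(\rho)$ and $\Pi^\circ$ is the completion of $L$.

If $\rho$ is absolutely irreducible, then $\Pi=\Pi(\rho)$ by \cite{BB10,Col10}. Otherwise write $\rho^{ss}=\eta\oplus\eta'$, where $\eta$ has weight $h$ and $\eta'$ has weight $h'$. Then $\Pi$ is the continuous induction $\Ind_B^G(\eta'\varepsilon\otimes\eta)$ by \cite[Proposition 2.2.1]{BE10}. It is absolutely irreducible, since the hypothesis on inertia gives $\eta'\varepsilon\neq\eta$. In both cases $\Pi$ has parameter $\rho^{ss}$, and we conclude by Lemma \ref{LemTrace}(1) and naturality.
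\end{proof}

\subsection{Products of copies of $\GL_2(\Qp)$}

Let $\mathbf{G}=\prod_vG$ be a finite product. A locally admissible torsion representation of $\mathbf{G}$ is locally admissible for each factor. It therefore carries operators $t_v(\gamma)$, which commute with $\mathbf{G}$ by naturality.

\begin{prop}\label{PropProduct}
Let $H$ be an admissible torsion representation of $\mathbf{G}$. After enlarging $\n{O}$, there are a finite product $R$ of complete Noetherian local $\n{O}$-algebras with finite residue fields, and an exact faithful contravariant functor $\mathbf{m}$ from subquotients of $H$ to finitely generated $R$-modules, with the following properties.
\begin{enumerate}
\item The operators $t_v(\gamma)$ act on $\mathbf{m}(H)$ through continuous two-dimensional pseudocharacters $t_v:G_{\Qp}\to R$. Their values topologically generate each local factor of $R$.
\item Let $H_1\subset H$ be a subrepresentation with $\mathbf{m}(H_1)$ finite over $\n{O}$. Then $\widehat{H}_1$ has finite length, and it is zero only if $\mathbf{m}(H_1)[1/p]=0$. After a finite extension of $E$, its Jordan--H\"older factors are completed tensor products of absolutely irreducible admissible Banach representations of $G$.
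\end{enumerate}
\end{prop}

\begin{proof}
Theorem \ref{TheoPaskunas}(1) extends to $\mathbf{G}$. Its blocks are indexed by tuples of blocks for $G$, and the corresponding projective generator is $\widehat{\bigotimes}_vQ_v$, with endomorphism ring $\widehat{\bigotimes}_v\n{E}_v$. See \cite[Appendix B]{GN22} and \cite[\S 3.3]{Pan22a}.

The socle of $H$ has finite length. After enlarging $\n{O}$ and passing to one of finitely many canonical summands, we may twist as in Lemma \ref{LemTrace} and obtain an object $H'$ of a single block with fixed central character. It has a commuting action of $\Lambda=\widehat{\bigotimes}_v\n{O}[[\Gamma]]$. Put
\[
\mathbf{m}(H)=\Hom\bigl(\widehat{\textstyle\bigotimes}_vQ_v,\,H'^\vee\bigr),\qquad R=\Lambda\,\widehat{\otimes}\,\widehat{\textstyle\bigotimes}_vR_v^{\zeta_v},
\]
and define $\mathbf{m}$ on subquotients in the same way.

The quotient $\mathbf{m}(H)/\m_\Lambda$ corresponds to the admissible representation $H[\m_\Lambda]$, whose socle has finite length. By Nakayama's lemma, $\mathbf{m}(H)$ is finitely generated over $\Lambda\widehat{\otimes}\widehat{\bigotimes}_v\n{E}_v$, and hence over $R$. The values of $t_v$ generate those of its determinant, hence those of $\psi_v^{1/2}$ and of $t^{\zeta_v}$. This proves (1).

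For (2), the anti-equivalence matches closed subrepresentations of $\widehat{H}_1$ with quotients of the finite-dimensional module $\mathbf{m}(H_1)[1/p]$. After extending $E$, the simple subquotients of this module are tensor products of absolutely simple modules over the rings $(\n{O}[[\Gamma]]\widehat{\otimes}\n{E}_v)[1/p]$. On Pontryagin duals, the inverse functor is the completed tensor product with $\widehat{\bigotimes}_vQ_v$, which respects this factorization. Now apply Theorem \ref{TheoPaskunas}(3).
\end{proof}

\subsection{Ordinary parts for $\GL_4$}

Let $P=MN\subset\GL_4(\Qp)$ be the block upper triangular parabolic with $M=G\times G$. Put
\[
N_0=N\cap\GL_4(\Zp),\qquad M^+=\{m\in M: mN_0m^{-1}\subset N_0\}.
\]
The monoid $M^+$ acts on the $N_0$-cohomology of a smooth representation of $P$ by the Hecke action, that is, by the action of $m$ followed by corestriction from $mN_0m^{-1}$ to $N_0$ \cite[\S 3.1]{Eme10}. Let $U$ be the operator given by $\diag(p,p,1,1)$.

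Let $A$ be a torsion $\n{O}[M^+]$-module which is a union of finite $U$-stable submodules. Then $A$ is the direct sum of a part on which $U$ is locally nilpotent and a part $A^{\mathrm{ord}}$ on which $U$ is bijective. The functor $A\mapsto A^{\mathrm{ord}}$ is exact, and the action of $M^+$ on $A^{\mathrm{ord}}$ extends uniquely to $M$.

\begin{definition}
On a locally admissible torsion representation of $M$, we put
\[
\tau(\gamma)=t_1(\gamma)+\varepsilon(\gamma)^{-2}t_2(\gamma),
\]
where $t_i$ is the operator of Lemma \ref{LemTrace} for the $i$-th block.
\end{definition}

\begin{lem}\label{LemClassical}
Let $\varrho:G_{\Qp}\to\GL_4(E)$ be de Rham with weights $\lambda_4<\lambda_3+1<\lambda_2+2<\lambda_1+3$. Suppose that $\WD(\varrho)$ is a sum of four characters that are pairwise distinct on inertia, and let $\rec^T(\pi)=\WD(\varrho)$. Let $\Sigma$ be a locally admissible torsion representation of $M$, and let
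\[
f:\pi^{N_0}\otimes(V_\lambda^\vee)^N\longrightarrow\Sigma
\]
be $\n{O}[M^+]$-linear. Then $\tau(\gamma)=\tr\varrho(\gamma)$ on the image of $f$.
\end{lem}

\begin{proof}
The operator $U$ is locally finite on the source. Let $Y$ be a finite-dimensional $U$-stable subspace. As $\Sigma$ is torsion, $f$ kills a lattice in $Y$. If the eigenvalues of $U$ on $Y$ have absolute value less than $1$, then $U^jf(y)=0$ for $y\in Y$ and $j$ large, so $f(Y)=0$. If they have absolute value greater than $1$, then $f(y)=U^jf(U^{-j}y)=0$ for $j$ large. It remains to consider the part of the source where the eigenvalues of $U$ are units.

By Casselman's canonical lifting \cite[\S 4.3]{Eme06b}, the part of $\pi^{N_0}$ on which $U$ is invertible is the normalized Jacquet module twisted by $\delta_P^{-1/2}=|\det|^{-1}\otimes|\det|$. The normalized Jacquet module of the principal series $\pi$ has six constituents $\sigma_1\otimes\sigma_2$, one for each ordered decomposition $\WD(\varrho)=W_1\oplus W_2$ into two planes. They lie in distinct Bernstein components, so it is their direct sum. With $\pi_1=\sigma_1\otimes|\det|^{-1}$ and $\pi_2=\sigma_2\otimes|\det|$, we have
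\[
\rec^T(\pi_1)=W_1,\qquad \rec^T(\pi_2)=W_2\otimes|\cdot|^2.
\]
The corresponding summand of the source of $f$ is
\begin{equation}\label{eqSummand}
\bigl(\pi_1\otimes V^\vee_{(\lambda_3,\lambda_4)}\bigr)\otimes\bigl(\pi_2\otimes V^\vee_{(\lambda_1,\lambda_2)}\bigr).
\end{equation}

Let $D_1\subset D_{\mathrm{pst}}(\varrho)$ be the subobject given by $W_1$. On \eqref{eqSummand} the operator $U$ is a scalar of valuation $t_N(D_1)-(\lambda_4+\lambda_3+1)$. Suppose that it is a unit. Since $\lambda_4$ and $\lambda_3+1$ are the two smallest weights, weak admissibility gives
\[
\lambda_4+\lambda_3+1\leq t_H(D_1)\leq t_N(D_1)=\lambda_4+\lambda_3+1.
\]
Thus $D_1$ comes from a subrepresentation $\rho_1\subset\varrho$ with weights $\lambda_4,\lambda_3+1$. Put $\rho_2=\varrho/\rho_1$. Then \eqref{eqSummand} is $\BS(\rho_1)\otimes\BS(\rho_2\otimes\varepsilon^2)$. By Lemma \ref{LemBS}, on its image $t_1=\tr\rho_1$ and $t_2=\varepsilon^2\tr\rho_2$. Hence $\tau=\tr\varrho$ there.
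\end{proof}

We turn to parabolic inductions. Write $\mathbf{M}=M^r$ and $\mathbf{N}_0=N_0^r$, and let $\Ind$ denote smooth induction from $P^r$ to $\GL_4(\Qp)^r$. We let $M$ and $M^+$ act through the first factor. For a representation $Y$ of $M$, let $Y^w$ be the representation obtained by exchanging the two blocks. Define a character of $M$ by
\[
\alpha(g_1,g_2)=\varepsilon(\det g_1)^2\,\varepsilon(\det g_2)^{-2}.
\]

\begin{lem}\label{LemCells}
Let $C$ be a bounded below complex of torsion representations of $\mathbf{M}$, inflated to $P^r$. The $M^+$-module $H^{4r-1}(\mathbf{N}_0,\Ind C)$ has the following subquotients, functorially for $C$ in the derived category:
\begin{enumerate}
\item $H^q(C)^w$, for $3\leq q\leq 4r-1$;
\item $H^q(C)\otimes\alpha^{-1}$, for $0\leq q\leq 4r-5$.
\end{enumerate}
\end{lem}

\begin{proof}
First consider one factor. Evaluation at $1$ is a $P$-equivariant map $\Ind_P^{\GL_4}C\to C$, and we claim that it is surjective on $N_0$-cohomology. Let $K(m)\subset\GL_4(\Zp)$ be the group of matrices congruent to an element of $N_0$ modulo $p^m$, and put $M(m)=M\cap K(m)$. For $y\in C^{M(m)}$ there is a unique element of the induction that is supported on $PK(m)$ and equals $y$ on $K(m)$. This defines an $N_0$-equivariant section over the subcomplex $C^{M(m)}$. The claim follows, since cohomology commutes with the union over $m$.

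These sections commute with the groups in the other factors. Evaluating at $1$ in the last $r-1$ factors therefore gives an $M^+$-equivariant surjection
\[
H^{4r-1}(\mathbf{N}_0,\Ind C)\longrightarrow H^{4r-1}(\mathbf{N}_0,\Ind_P^{\GL_4}C),
\]
where on the right we induce only in the first factor. The group $N_0^{r-1}\cong\Zp^{4(r-1)}$ acts trivially on the complex on the right. By the K\"unneth formula the target is
\[
\bigoplus_{j=0}^{4(r-1)}H^{4r-1-j}(N_0,\Ind_P^{\GL_4}C)\otimes_{\n{O}}{\textstyle\bigwedge}^j\n{O}^{4(r-1)}.
\]
So $H^i(N_0,\Ind_P^{\GL_4}C)$ is a quotient of our module for each $3\leq i\leq4r-1$.

Let $w$ be the permutation matrix that exchanges the blocks. The functions supported on $PwN_0$ form a subcomplex of $\Ind_P^{\GL_4}C$ stable under $N_0$ and $M^+$. It is a direct summand for the action of $N_0$, because $PwN_0$ is open and closed. It is induced from the trivial subgroup of $N_0$, so evaluation at $w$ identifies its $N_0$-cohomology in degree $i$ with $H^i(C)$. For an $N_0$-invariant $f$ in this subcomplex and $m\in M^+$, the Hecke action gives
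\[
(m\cdot f)(w)=\sum_{u\in N_0/mN_0m^{-1}}f(wum)=f(wm)=(wmw^{-1})f(w).
\]
Hence $H^i(C)^w$ is a submodule of $H^i(N_0,\Ind_P^{\GL_4}C)$. This proves (1).

For (2), evaluate at $1$ in the first factor as well, obtaining the quotient $H^i(N_0,C)$. Since $N_0$ acts trivially on $C$, the spectral sequence $H^a(N_0,H^b(C))\Rightarrow H^{a+b}(N_0,C)$ degenerates. So $H^4(N_0,H^{i-4}(C))$ is a subquotient. The Hecke action on this top-degree cohomology group identifies it with $H^{i-4}(C)\otimes\alpha^{-1}$ \cite[\S 3.5]{Eme10}, as $\alpha$ is $\varepsilon$ composed with the determinant of the adjoint action on $N$.
\end{proof}

\begin{remark}\label{RemarkBianchi}
For $r\geq2$ the two ranges in Lemma \ref{LemCells} together cover $0\leq q\leq 4r-1$. For $r=1$ they miss the degrees $1$ and $2$, which carry the non-Eisenstein cohomology of Bianchi groups.
\end{remark}

\section{The cohomology of the unitary Shimura variety}\label{SectionUnitary}

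In this section we prove \eqref{eqIntroIdentity}. We first establish the corresponding identity in the top compactly supported cohomology of the unitary Shimura variety, and then pass to the boundary.

\subsection{The Shimura variety and its boundary}\label{SubsectionSetup}

Let $\wG$ be the quasi-split unitary group in four variables for $F/F^+$, with the integral model and Siegel parabolic $\widetilde{P}=\widetilde{M}\widetilde{N}$ of \cite[\S 2.2]{ACC}. Thus $\widetilde{M}=\mathrm{Res}_{F/F^+}\GL_2$. A place $v\mid p$ of $F$, lying above $\bar v$, gives an isomorphism $\wG(F^+_{\bar v})\cong\GL_4(\Qp)$. It carries $\widetilde{P}$ to $P$, and on the Levi subgroup it is
\begin{equation}\label{eqLevi}
\GL_2(F_v)\times\GL_2(F_{v^c})\longrightarrow M,\qquad (g_v,g_{v^c})\longmapsto\diag(\theta(g_{v^c}),g_v).
\end{equation}
Fix $v$, and identify $\wG(F^+\otimes\Qp)$ with $\GL_4(\Qp)^r$ so that the first factor is the one given by $v$.

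In this section we allow any tame level of the form $K^p=\wK^p\cap\widetilde{M}$, where $\wK^p$ is a neat product of compact open subgroups of integral points. We require that $\wK^p$ be maximal outside $S$ and that $\wK^p\cap\widetilde{P}=K^p\ltimes(\wK^p\cap\widetilde{N})$. Here $S$ is a finite set of rational primes containing $p$ and the primes ramified in $F$. Principal congruence subgroups of level at least $3$ are of this form.

For a compact open subgroup $J\subset\GL_4(\Qp)^r$, let $\wX_J$ be the locally symmetric space of $\wG$ of level $\wK^pJ$. It has complex dimension $d=4r$. Let $\partial\wX_J$ be its Borel--Serre boundary. When $J$ is compact but not open, we take the limit of these spaces over the compact open subgroups containing $J$, and the corresponding colimit in cohomology.

Let $\widetilde{\bb{T}}^S$ be the spherical Hecke algebra of $\wG$ outside $S$, and let $\n{S}:\widetilde{\bb{T}}^S\to\bb{T}^S$ be the unnormalized Satake transform. On Galois representations it corresponds to
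\begin{equation}\label{eqSatake}
\rho\longmapsto\rho\oplus(\rho^{c,\vee}\otimes\varepsilon^{-3});
\end{equation}
see \cite[\S\S 2.2--2.4]{ACC}. Put $\wm=\n{S}^{-1}(\m)$. Throughout this section we assume that $\m$ is non-Eisenstein and that the four-dimensional representation $\overline{\rho}_{\wm}$ is decomposed generic. We need three known results.

\begin{theo}[{\cite[Theorem 1.1]{CS24}}]\label{TheoCS}
For every compact open $J$, one has $H^i(\wX_J,\n{O}/p)_{\wm}=0$ for $i<d$, and $H^i_c(\wX_J,\n{O}/p)_{\wm}=0$ for $i>d$.
\end{theo}

The first statement extends to coefficients in any finite $\n{O}[J]$-module, by resolving it on the right by modules induced from a small open subgroup. The second extends in the same way, using a resolution on the left. Both then hold for $J$-stable lattices, and for $E/\n{O}$ at any compact level.

\begin{theo}[{\cite[Theorem 2.4.2]{ACC}, \cite[Theorem 4.1.3]{CN23}}]\label{TheoBoundary}
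There is a bounded below complex $C$ of torsion representations of $\mathbf{M}$, with an action of $\bb{T}^S$ in the derived category, such that $H^q(C)=H^q_\m$ and the following holds. The complex $\Ind C$ is a direct summand of the $\wm$-localized completed cohomology complex of the boundary with coefficients in $E/\n{O}$, compatibly with $\GL_4(\Qp)^r$ and with $\n{S}$. In particular, $H^i(\mathbf{N}_0,\Ind C)$ is a direct summand of $H^i(\partial\wX_{\mathbf{N}_0},E/\n{O})_{\wm}$ as a module over $\widetilde{\bb{T}}^S$ and $M^+$.
\end{theo}

The statement in \cite{CN23} has finite coefficients. Its maps come from the inclusion of the Siegel stratum and from the projection of that stratum to the space of the Levi subgroup. They are natural in the coefficients, so the statement passes to $E/\n{O}$.

Let $\lambda$ be a dominant weight of $\GL_4^r$, and let $(\lambda_1,\dots,\lambda_4)$ be its first component. We call $\lambda$ \emph{asymmetric} if $\lambda_1-\lambda_2\neq\lambda_3-\lambda_4$. Put
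\[
A_\lambda=\varinjlim_JH^d_c(\wX_J,V_\lambda)_{\wm}.
\]

\begin{theo}[{\cite[Theorems 2.3.3 and 2.4.11]{ACC}}]\label{TheoCuspidal}
If $\lambda$ is asymmetric, then $A_\lambda\otimes_E\overline{\bb{Q}}_p$ is a direct sum of representations $(\pi^\infty)^{\wK^p}$, where $\pi$ is a cuspidal automorphic representation of $\wG$ of weight $\lambda$. To each such $\pi$ is attached a representation $\varrho_\pi:G_F\to\GL_4(\overline{\bb{Q}}_p)$, unramified outside $S$ and matching the Hecke eigenvalues. At $v$ it is de Rham with weights $\lambda_4,\lambda_3+1,\lambda_2+2,\lambda_1+3$, and
\[
\WD(\varrho_\pi|_{G_{F_v}})^{F\text{-}ss}=\rec^T(\pi_{\bar v}).
\]
\end{theo}

The first assertion follows from the proof of \cite[Theorem 2.4.11]{ACC}. Its hypothesis is that none of the Kostant weights of $\lambda$ for $\widetilde{M}$ is the weight of a cuspidal representation. This hypothesis also makes the rational boundary cohomology vanish at $\wm$, so compact supports make no difference.

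Let us check the hypothesis. A Kostant weight splits the four Hodge--Tate weights above into two pairs. By Clozel's purity lemma, it can be cuspidal only if the two pairs have the same difference. The outer and inner pairs never do, and each of the other two splittings does so exactly when $\lambda_1-\lambda_2=\lambda_3-\lambda_4$.

\subsection{The top degree}

Put $A=H^d_c(\wX_{\mathbf{N}_0},E/\n{O})_{\wm}$. The monoid $M^+$ of the first factor acts on $A$ by pullback followed by trace, which is the Hecke action. Every class comes from the cohomology, with finite coefficients, of an open level whose first factor is $K(m)$ for some $m$. Pullback from this level commutes with $U$. So $A$ is a union of finite $U$-stable submodules, and $A^{\mathrm{ord}}$ is defined.

\begin{lem}\label{LemAdmissible}
The representation $A^{\mathrm{ord}}$ of $M$ is locally admissible.
\end{lem}

\begin{proof}
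It is the colimit of the modules $H^d_c(\wX_{N_0\times J'},\n{O}/p^m)^{\mathrm{ord}}_{\wm}$, over $m$ and over the compact open subgroups $J'$ containing $N_0^{r-1}$. There is an $M^+$-equivariant spectral sequence
\[
H^a\bigl(N_0,H^b_c(\wX_{\{1\}\times J'},\n{O}/p^m)\bigr)\Longrightarrow H^{a+b}_c(\wX_{N_0\times J'},\n{O}/p^m).
\]
The groups $H^b_c(\wX_{\{1\}\times J'},\n{O}/p^m)$ are admissible representations of $\GL_4(\Qp)$ \cite{Eme06a}. By \cite[Theorem 3.4.7]{Eme10}, the ordinary parts of their $N_0$-cohomology groups are admissible representations of $M$. The lemma follows from the exactness of ordinary parts.
\end{proof}

Let $\varphi\in(V_\lambda^\vee)^{N^r}$. The formula $y\mapsto\varphi(g_p^{-1}y)\bmod\n{O}$, where $g_p$ is the adelic coordinate at $p$, defines a map on $\wX_{\mathbf{N}_0}$ from the local system $V_\lambda$ to the constant sheaf $E/\n{O}$. Taking cohomology gives an $\n{O}$-linear map
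\begin{equation}\label{eqIota}
\iota_\lambda:A_\lambda^{\mathbf{N}_0}\otimes_E(V_\lambda^\vee)^{N^r}\longrightarrow A.
\end{equation}
At trivial level the same formula defines a $\GL_4(\Qp)^r$-equivariant pairing with all of $V_\lambda^\vee$. Hence $\iota_\lambda$ commutes with $M^+$, as well as with $\widetilde{\bb{T}}^S$.

Let $I\subset\GL_4(\Zp)$ be the upper triangular Iwahori subgroup. Since $p\geq5$, we can choose four distinct characters $\chi_i$ of $\bb{F}_p^\times$. They define a character $\chi(k)=\prod_i\chi_i(k_{ii})$ of $I$. Put $J_0=I\times\GL_4(\Zp)^{r-1}$, and regard $\chi$ as a character of $J_0$. Let $A_{\lambda,\chi}\subset A_\lambda^{\mathbf{N}_0}$ be the subspace on which $J_0$ acts by $\chi^{-1}$.

\begin{prop}\label{PropSpan}
The module $A$ is the sum of the submodules $\iota_\lambda(A_{\lambda,\chi}\otimes(V_\lambda^\vee)^{N^r})$, for $\lambda$ asymmetric.
\end{prop}

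\begin{proof}
Let $\n{V}\subset C^0(J_0/\mathbf{N}_0,E)$ be the span of the functions
\[
k\longmapsto\chi(k)^{-1}\varphi(k^{-1}y),\qquad \lambda\text{ asymmetric},\quad y\in V_\lambda,\quad \varphi\in(V_\lambda^\vee)^{N^r}.
\]
We claim that $\n{V}$ is dense. Multiplication by $\chi$ is an isometry, so we may omit that factor. If all weights $\lambda$ are allowed, we obtain the algebra of regular functions on the quasi-affine variety $(\GL_4/N)^r$. It separates the points of $J_0/\mathbf{N}_0$, so it is dense by the non-archimedean Stone--Weierstrass theorem.

Let $f$ be such a regular function. The entry $k_{11}$ of the first factor is right $N$-invariant and takes values in $\Zp^\times$ on $I$. Hence $k_{11}^af$ tends uniformly to $f$ for $a=(p-1)p^j$ and $j\to\infty$. The function $k_{11}^a$ is a matrix coefficient of $\Sym^a$ of the standard representation. By Pieri's rule, in every weight that occurs in $k_{11}^af$, one of $\lambda_1-\lambda_2$ and $\lambda_3-\lambda_4$ is at least $a-b$ and the other is at most $b$, where $b$ depends only on $f$. For $a$ large all these weights are asymmetric, which proves the claim.

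By density there is an exact sequence of $J_0$-modules
\[
0\longrightarrow\n{V}^\circ\longrightarrow\n{V}\longrightarrow C^\infty(J_0/\mathbf{N}_0,E/\n{O})\longrightarrow0.
\]
The kernel $\n{V}^\circ$ is a filtered union of $J_0$-stable lattices of finite rank. Thus $H^{d+1}_c(\wX_{J_0},\n{V}^\circ)_{\wm}=0$ by Theorem \ref{TheoCS}, and Shapiro's lemma gives a surjection
\[
H^d_c(\wX_{J_0},\n{V})_{\wm}\longrightarrow H^d_c\bigl(\wX_{J_0},C^\infty(J_0/\mathbf{N}_0,E/\n{O})\bigr)_{\wm}=A.
\]
Finally, $\n{V}$ is the direct sum over asymmetric $\lambda$ of the representations $V_\lambda\otimes\chi$, with multiplicity spaces $(V_\lambda^\vee)^{N^r}$. One has $H^d_c(\wX_{J_0},V_\lambda\otimes\chi)_{\wm}=A_{\lambda,\chi}$, and on this summand the surjection is $\iota_\lambda$ by construction.
\end{proof}

Let $\n{P}$ be the set of cuspidal representations $\pi$ that contribute to $A_{\lambda,\chi}$ for some asymmetric $\lambda$. Let $\widetilde{\bb{T}}$ be the closure of the image of $\widetilde{\bb{T}}^S$ in the product of the rings of integers of their $p$-adic coefficient fields. It is a profinite local ring. By Chebotarev's theorem, the traces of the $\varrho_\pi$ define a continuous four-dimensional pseudocharacter
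\[
\widetilde{t}:G_{F,S}\longrightarrow\widetilde{\bb{T}}.
\]
By Proposition \ref{PropSpan}, each element of $A$ lies in the image of a finite sum of the spaces $A_{\lambda,\chi}\otimes(V^\vee_\lambda)^{N^r}$. These are finite-dimensional semisimple Hecke modules. So the action of $\widetilde{\bb{T}}^S$ extends to a continuous action of $\widetilde{\bb{T}}$ on the discrete module $A$.

\begin{prop}\label{PropTopIdentity}
For every $\gamma\in G_{F_v}$ one has $\widetilde{t}(\gamma)=\tau(\gamma)$ on $A^{\mathrm{ord}}$.
\end{prop}

\begin{proof}
The operator $\tau(\gamma)$ is defined by Lemma \ref{LemAdmissible}. The equality can be checked on each vector after a finite extension of $E$. Compose \eqref{eqIota} with the projection to $A^{\mathrm{ord}}$, and fix vectors in all tensor factors away from $\bar v$. By Proposition \ref{PropSpan} and Theorem \ref{TheoCuspidal}, it suffices to check the equality on the image of an $M^+$-equivariant map
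\[
\pi_{\bar v}^{N_0}\otimes(V_{(\lambda_1,\dots,\lambda_4)}^\vee)^N\longrightarrow A^{\mathrm{ord}},\qquad\pi\in\n{P},
\]
on which $\widetilde{t}(\gamma)$ acts by $\tr\varrho_\pi(\gamma)$.

The representation $\pi_{\bar v}$ contains the character $\chi^{-1}$ of $I$. By \cite{Roc98}, it is a principal series whose four inducing characters are pairwise distinct on $\Zp^\times$. By Theorem \ref{TheoCuspidal}, $\WD(\varrho_\pi|_{G_{F_v}})$ is then a sum of four characters that are pairwise distinct on inertia, and it equals $\rec^T(\pi_{\bar v})$. Lemma \ref{LemClassical} shows that $\tau(\gamma)$ also acts by $\tr\varrho_\pi(\gamma)$.
\end{proof}

\subsection{Passing to the boundary}

\begin{theo}\label{TheoIdentity}
Under the assumptions of \S\ref{SubsectionSetup}, there is a continuous four-dimensional pseudocharacter $\widetilde{t}:G_{F,S}\to\bb{T}$ with the following properties.
\begin{enumerate}
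\item For every continuous $x:\bb{T}\to\n{O}$, one has $x\circ\widetilde{t}=\tr\rho_x+\varepsilon^{-3}\tr\rho_x^{c,\vee}$.
\item For every $q$, every $v\mid p$ and every $\gamma\in G_{F_v}=G_{\Qp}$, one has
\[
\widetilde{t}(\gamma)=t_v(\gamma)+\varepsilon(\gamma)^{-3}t_{v^c}(\gamma^{-1})\quad\text{in }\End(H^q_\m).
\]
\end{enumerate}
\end{theo}

\begin{proof}
By Theorem \ref{TheoCS} we have $H^{d-1}(\wX_{\mathbf{N}_0},E/\n{O})_{\wm}=0$. The long exact sequence of the boundary therefore gives an injection
\[
H^{d-1}(\partial\wX_{\mathbf{N}_0},E/\n{O})_{\wm}\hookrightarrow A,
\]
equivariant for $M^+$ and $\widetilde{\bb{T}}^S$. Since $d-1=4r-1$ and $r\geq2$, Theorem \ref{TheoBoundary} and Lemma \ref{LemCells} show that for every $0\leq q\leq4r-1$ one of
\[
(H^q_\m)^w,\qquad H^q_\m\otimes\alpha^{-1}
\]
is an equivariant subquotient of $A$. The operator $U$ is bijective on it, so it is a subquotient of $A^{\mathrm{ord}}$. For all other $q$ we have $H^q_\m=0$.

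It follows that $\n{S}$ extends to a continuous map $\widetilde{\bb{T}}\to\bb{T}$. We define $\widetilde{t}$ by composing with it. Its values at Frobenius elements are images under $\n{S}$ of fixed Hecke operators, so it does not depend on the choice of $v$. Property (1) follows from \eqref{eqSatake}.

By Proposition \ref{PropTopIdentity} and naturality, $\widetilde{t}(\gamma)=\tau(\gamma)$ on the subquotient. It remains to compute $\tau$ from \eqref{eqLevi} and Lemma \ref{LemTrace}. On $(H^q_\m)^w$ we have
\[
t_1(\gamma)=t_v(\gamma),\qquad t_2(\gamma)=\varepsilon(\gamma)^{-1}t_{v^c}(\gamma^{-1}).
\]
On $H^q_\m\otimes\alpha^{-1}$ we have
\[
t_1(\gamma)=\varepsilon(\gamma)^{-3}t_{v^c}(\gamma^{-1}),\qquad t_2(\gamma)=\varepsilon(\gamma)^2t_v(\gamma).
\]
In both cases $\tau=t_1+\varepsilon^{-2}t_2$ is the right-hand side of (2).
\end{proof}

\section{Local-global compatibility and classicality}\label{SectionMain}

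We return to the hypotheses of the introduction, so that $\m$ is non-Eisenstein and $\overline{\rho}_\m$ is decomposed generic. Put $H=\bigoplus_qH^q_\m$.

We first explain why Theorem \ref{TheoIdentity} applies after a twist. Let $\ell$ be a prime at which $\overline{\rho}_\m$ is decomposed generic. Choose a large prime $s$ and a prime $\ell'\notin S$ modulo which $\ell$ has order $s$. Let $\psi$ be a Dirichlet character modulo $\ell'$, of $s$-power order, with $\psi(\ell)\neq1$, and regard it as a character of $G_F$. Twisting $\overline{\rho}_\m$ by $\psi$ multiplies the ratios of Frobenius eigenvalues between the two summands of \eqref{eqSatake} by $\psi(\ell)^{\pm2}$, at every $w\mid\ell$. So for $s$ large the four-dimensional representation becomes decomposed generic.

At the places above $\ell'$, replace $\wK^p$ by the group of elements whose reduction lies in $\widetilde{P}$ and has Levi part killed by $\psi\circ\det$. The new level is of the type allowed in \S\ref{SubsectionSetup}, and $K^p$ has been replaced by a subgroup of index prime to $p$. Hence $H\otimes\psi\circ\det$ is a direct summand of the completed cohomology at the new level, equivariantly for $\prod_{v\mid p}\GL_2(F_v)$ and the Hecke operators outside $S\cup\{\ell'\}$. It inherits the conclusions of Theorem \ref{TheoIdentity}, with $S$ replaced by $S\cup\{\ell'\}$.

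The statements below are invariant under this twist. We may therefore assume that the conclusions of Theorem \ref{TheoIdentity} hold for $H$.

\subsection{The Hecke eigenspaces}

Let $R$ and $\mathbf{m}$ be given by Proposition \ref{PropProduct} for $H$.

\begin{prop}\label{PropFinite}
The ring $\bb{T}$ is Noetherian, and $\mathbf{m}(H)$ is a faithful finitely generated $\bb{T}$-module.
\end{prop}

\begin{proof}
The module is faithful because the functor $\mathbf{m}$ is faithful. Let $\widetilde{R}$ be the universal deformation ring of the residual pseudocharacter of $\widetilde{t}$. It is complete, local and Noetherian \cite{Che14}, and it acts on $H$ through $\bb{T}$. It suffices to show that $\mathbf{m}(H)$ is finite over $\widetilde{R}$, for then $\bb{T}\subset\End_{\widetilde{R}}(\mathbf{m}(H))$ is finite over $\widetilde{R}$ too. By Nakayama's lemma for compact modules, we must show that the finitely generated $R$-module $\mathbf{m}(H)/\m_{\widetilde{R}}$ is finite.

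Let $\mathfrak{q}\subset R$ be a prime in its support. By Theorem \ref{TheoIdentity}(2), we have in $R/\mathfrak{q}$
\[
t_v(\gamma)+\varepsilon(\gamma)^{-3}t_{v^c}(\gamma^{-1})=\tr\overline{\rho}_{\wm}(\gamma)\qquad(\gamma\in G_{F_v}).
\]
Over an algebraic closure of the fraction field of $R/\mathfrak{q}$, each term on the left is the trace of a semisimple two-dimensional representation. Since $p>4$, a semisimple four-dimensional representation is determined by its trace. So $t_v$ is the trace of a summand of $(\overline{\rho}_{\wm}|_{G_{F_v}})^{ss}$, and its values lie in a finite field.

The values of the $t_v$ topologically generate $R/\mathfrak{q}$, so $R/\mathfrak{q}$ is finite. Thus the support consists of maximal ideals, and the module is finite.
\end{proof}

\begin{lem}\label{LemSeparate}
Let $x:\bb{T}\to\n{O}$ be continuous. For every $q$ and every $v\mid p$, the operator $t_v(\gamma)$ acts on $\widehat{H}^q[x]$ by the scalar $\tr\rho_{x,v}(\gamma)$.
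\end{lem}

\begin{proof}
Consider the endomorphisms of $\widehat{H}^q[x]$ given by
\[
a(\gamma)=t_v(\gamma)-\tr\rho_{x,v}(\gamma),\qquad b(\gamma)=\varepsilon(\gamma)^{-3}\bigl(t_{v^c}(\gamma^{-1})-\tr\rho_{x,v^c}(\gamma^{-1})\bigr).
\]
Theorem \ref{TheoIdentity} gives $a+b=0$.

Let $\kappa:G_F\to1+p\Zp$ be the pro-$p$ part of $\varepsilon$, regarded also as an idele class character. Multiplication by $\kappa\circ\det$ is an automorphism of the constant sheaf $E/\n{O}$ on $\varprojlim X_{K_p}$. It induces an automorphism of $H^q$, which preserves $H^q_\m$ since $\kappa\equiv1\bmod p$. In this way $\widehat{H}^q[x]\otimes\kappa\circ\det$ is identified with $\widehat{H}^q[x']$, where $\rho_{x'}=\rho_x\otimes\kappa$. Theorem \ref{TheoIdentity} for $x'$ and Lemma \ref{LemTrace}(2) now give $\kappa a+\kappa^{-1}b=0$.

The two equations show that $a(\gamma)=0$ whenever $\kappa(\gamma)\neq1$. These elements are dense in $G_{\Qp}$, and $a$ is continuous in $\gamma$ on each vector. So $a=0$.
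\end{proof}

\begin{theo}\label{TheoLGC}
Let $x:\bb{T}\to\n{O}$ be continuous, with kernel $\mathfrak{p}$.
\begin{enumerate}
\item Each $\widehat{H}^q[x]$ has finite length. It is non-zero if $\mathfrak{p}$ lies in the support of $\mathbf{m}(H^q_\m)$, and this happens for at least one $q$.
\item After a finite extension of $E$, every Jordan--H\"older factor of $\widehat{H}^q[x]$ is of the form $\widehat{\bigotimes}_{v\mid p}\Pi_v$, where $\Pi_v$ has parameter $\rho_{x,v}^{ss}$.
\end{enumerate}
\end{theo}

\begin{proof}
By Proposition \ref{PropFinite} the ideal $\mathfrak{p}$ is finitely generated. The exactness of $\mathbf{m}$ then gives
\[
\mathbf{m}(H^q_\m[\mathfrak{p}])=\mathbf{m}(H^q_\m)/\mathfrak{p}\,\mathbf{m}(H^q_\m).
\]
This module is finite over $\n{O}$. It has positive rank exactly when $\mathfrak{p}$ is in the support of $\mathbf{m}(H^q_\m)$. Since $\mathbf{m}(H)$ is faithful and finitely generated over $\bb{T}$, this happens for some $q$. The Banach space attached to $H^q_\m[\mathfrak{p}]$ is $\widehat{H}^q[x]$, so (1) follows from Proposition \ref{PropProduct}(2).

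The same proposition shows that each Jordan--H\"older factor is a tensor product $\widehat{\bigotimes}_v\Pi_v$. On it, $t_v$ acts by the trace of the parameter of $\Pi_v$. By Lemma \ref{LemSeparate}, this parameter is $\rho_{x,v}^{ss}$.
\end{proof}

\subsection{The classicality theorem}

\begin{theo}\label{TheoClassicality}
Let $x:\bb{T}\to\n{O}$ be continuous. Suppose that $\rho_{x,v}$ is absolutely irreducible and de Rham with distinct Hodge--Tate weights for every $v\mid p$. Then $x$ is the eigensystem of a regular algebraic cuspidal automorphic representation of $\GL_2(\bb{A}_F)$.
\end{theo}

\begin{proof}
Let $q$ be the least degree for which $\ker x$ is in the support of $\mathbf{m}(H^q_\m)$. The modules $\mathbf{m}(H^j_\m)$ are finite over $\bb{T}$, and $\mathbf{m}$ is faithful. So there is $h\in\bb{T}$ with $x(h)\neq0$ that kills $H^j_\m$ for all $j<q$.

By Theorem \ref{TheoLGC}, the representation $\widehat{H}^q[x]$ is non-zero of finite length. After extending $E$, it therefore contains $\widehat{\bigotimes}_v\Pi(\rho_{x,v})$. Each $\Pi(\rho_{x,v})$ has non-zero locally algebraic vectors. Hence there are an irreducible algebraic representation $V$ of $\prod_{v\mid p}\GL_2$ and a compact open subgroup $K_p$ such that
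\begin{equation}\label{eqAlgVectors}
(\widehat{H}^q[x]\otimes_EV)^{K_p}\neq0.
\end{equation}

Choose a $K_p$-stable lattice $V^\circ\subset V$, and consider the $\bb{T}^S$-equivariant Hochschild--Serre spectral sequence
\[
H^i(K_p,H^j_\m\otimes_{\n{O}}V^\circ)\Longrightarrow H^{i+j}(X_{K_p},V/V^\circ)_\m.
\]
By admissibility its terms are cofinitely generated $\n{O}$-modules. On such modules the functor $\Hom_{\n{O}}(E/\n{O},-)[1/p]$ is exact. Applying it gives a spectral sequence of finite-dimensional vector spaces, with abutment $H^{i+j}(X_{K_p},V)_\m$ and with $E_2^{0,q}=(\widehat{H}^q_\m\otimes V)^{K_p}$.

Pass to the generalized eigenspaces of $x|_{\bb{T}^S}$. On the $E_2$-terms the action of $\bb{T}^S$ extends continuously to $\bb{T}$, so $h$ is invertible on these generalized eigenspaces. They therefore vanish for $j<q$, and the generalized eigenspace in $E_2^{0,q}$ survives to the abutment. It is non-zero by \eqref{eqAlgVectors}. Thus $x$ occurs in $H^q(X_{K_p},V)_\m$.

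Since $\m$ is non-Eisenstein, every eigensystem in this space comes from a regular algebraic cuspidal automorphic representation, by Franke's theorem; see \cite[Theorem 2.4.10]{ACC}.
\end{proof}

\subsubsection{Relation to earlier work}

For modular curves, local-global compatibility and its application to classicality are due to Emerton \cite{Eme11}. The idea of comparing the Bernstein centre with the Hecke algebra on a dense set of crystabelline points is used by Pan \cite{Pan22a} and by Pa\v{s}k\=unas and Tung \cite{PT21}, and builds on the density arguments of \cite{CDP14}. We owe to those papers the formulation in terms of pseudocharacters, as well as the route from it to finiteness and classicality. In their settings the classical points are dense in the Hecke algebra under study.

Over CM fields, Gee and Newton \cite{GN22} conjecture local-global compatibility for patched completed homology, and derive consequences for the Fontaine--Mazur conjecture conditionally on it. Theorem \ref{TheoLGC} proves the statement about constituents of Hecke eigenspaces that this conjecture suggests. It does not prove the conjecture itself, which also describes extensions and the patched module.

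The use of the boundary of a unitary Shimura variety, and of twists to separate the two halves of \eqref{eqSatake}, goes back to \cite{HLTT16} and \cite{Sch15}. Shifting degrees through the cohomology of the unipotent radical, and choosing weights that exclude Eisenstein classes, are ideas of \cite{ACC}. Ordinary parts for the Siegel parabolic were brought into the subject by Caraiani and Newton \cite{CN23}, and Lemma \ref{LemCells} is a variant of their computation for induced representations.

The papers \cite{ACC,CN23,Hev23,AHTW26} start from a cohomology class with algebraic coefficients and deduce $p$-adic Hodge-theoretic properties of its Galois representation. Theorem \ref{TheoClassicality} goes in the opposite direction. For completed cohomology itself, the closest work that we know is that of Ivan\v{c}i\'c and McDonald \cite{IM26} on infinitesimal characters for $\GL_n$ over CM fields. The infinitesimal character records the Sen weights, whereas for $n=2$ the operators $t_v$ record all of $\rho_{x,v}^{ss}$. The new step here is Proposition \ref{PropTopIdentity}, which identifies the Bernstein centre of the Levi subgroup on a module that is spanned by cusp forms and also contains the boundary cohomology.

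\begin{thebibliography}{AHTW26}

\bibitem[ACC+23]{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le Hung, J.~Newton, P.~Scholze, R.~Taylor and J.~Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. \textbf{197} (2023).

\bibitem[AHTW26]{AHTW26} L.~A'Campo, B.~Hevesi, J.~Thorne and D.~Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.

\bibitem[BB10]{BB10} L.~Berger and C.~Breuil, \emph{Sur quelques repr\'esentations potentiellement cristallines de $\GL_2(\Qp)$}, Ast\'erisque \textbf{330} (2010).

\bibitem[BE10]{BE10} C.~Breuil and M.~Emerton, \emph{Repr\'esentations $p$-adiques ordinaires de $\GL_2(\Qp)$ et compatibilit\'e local-global}, Ast\'erisque \textbf{331} (2010).

\bibitem[CN23]{CN23} A.~Caraiani and J.~Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.

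\bibitem[CS24]{CS24} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. \textbf{199} (2024).

\bibitem[Che14]{Che14} G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in Automorphic forms and Galois representations, vol.~1, Cambridge Univ. Press, 2014.

\bibitem[Col10]{Col10} P.~Colmez, \emph{Repr\'esentations de $\GL_2(\Qp)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque \textbf{330} (2010).

\bibitem[CDP14]{CDP14} P.~Colmez, G.~Dospinescu and V.~Pa\v{s}k\=unas, \emph{The $p$-adic local Langlands correspondence for $\GL_2(\Qp)$}, Camb. J. Math. \textbf{2} (2014).

\bibitem[Eme06a]{Eme06a} M.~Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. \textbf{164} (2006).

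\bibitem[Eme06b]{Eme06b} M.~Emerton, \emph{Jacquet modules of locally analytic representations of $p$-adic reductive groups I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{39} (2006).

\bibitem[Eme10]{Eme10} M.~Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups II}, Ast\'erisque \textbf{331} (2010).

\bibitem[Eme11]{Eme11} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_2/\bb{Q}$}, preprint, 2011.

\bibitem[GN22]{GN22} T.~Gee and J.~Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu \textbf{21} (2022).

\bibitem[HLTT16]{HLTT16} M.~Harris, K.-W.~Lan, R.~Taylor and J.~Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. \textbf{3} (2016).

\bibitem[Hev23]{Hev23} B.~Hevesi, \emph{Ordinary parts and local-global compatibility at $\ell=p$}, preprint, 2023.

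\bibitem[IM26]{IM26} J.~Ivan\v{c}i\'c and V.~McDonald, \emph{Infinitesimal characters for the completed cohomology of $\GL_n$ over CM fields}, arXiv:2605.03519.

\bibitem[Pan22a]{Pan22a} L.~Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[Pan22b]{Pan22b} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi \textbf{10} (2022).

\bibitem[Pa\v{s}13]{Pas13} V.~Pa\v{s}k\=unas, \emph{The image of Colmez's Montreal functor}, Publ. Math. IH\'ES \textbf{118} (2013).

\bibitem[PT21]{PT21} V.~Pa\v{s}k\=unas and S.-N.~Tung, \emph{Finiteness properties of the category of mod $p$ representations of $\GL_2(\Qp)$}, Forum Math. Sigma \textbf{9} (2021).

\bibitem[Roc98]{Roc98} A.~Roche, \emph{Types and Hecke algebras for principal series representations of split reductive $p$-adic groups}, Ann. Sci. \'Ecole Norm. Sup. \textbf{31} (1998).

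\bibitem[RC23]{RC23} J.~E.~Rodr\'iguez Camargo, \emph{$p$-adic Eichler--Shimura maps for the modular curve}, Compos. Math. \textbf{159} (2023).

\bibitem[Sch15]{Sch15} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. \textbf{182} (2015).

\end{thebibliography}

\end{document}
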